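\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}

\title[General projective bundles over surfaces]{Ample cones and Cox rings of general projective bundles over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
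We prove that the Chern classes of a very general stable bundle with large $c_2$ on a polarized surface decide which of its real twists by the polarization are ample. For such a bundle on $\PP^2$ this determines the nef and pseudoeffective cones of the projectivization, which are usually irrational, and shows that its Cox ring is not finitely generated.
\end{abstract}
\maketitle

\section{Introduction}

All varieties are defined over $\CC$. By a theorem of Hartshorne \cite{Hartshorne}, a semistable vector bundle on a curve is ample exactly when its degree is positive. On a surface with an ample divisor $H$, an ample bundle satisfies $c_1\cdot H>0$ and $c_1^2>c_2$ \cite{Kleiman}, but these inequalities are not sufficient even for stable bundles. The problem of deciding, from its Chern classes, whether a \emph{general} stable bundle is ample goes back to the work of Le Potier on $\PP^2$ \cite{LePotier}. On minimal rational surfaces, Huizenga and Kopper \cite{HuizengaKopper} solved it for globally generated bundles, and for sufficiently large multiples of a given Chern character. A finer problem asks which real twists of the bundle are ample. On $\PP^2$ this amounts to finding the ample cone of its projectivization.

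We solve both problems for twists by $H$, on every surface and in every rank, when $c_2$ is large. Let $S$ be a smooth projective surface with an ample divisor $H$. Throughout the paper we fix $r\geq 2$ and put
\[ \kappa=\binom{r+1}{2}.\]
For a bundle $V$ of rank $r$, let $\PP(V)$ be the bundle of one-dimensional quotients and $\xi$ its tautological class. We also write $H$ for the pullback of $H$ to $\PP(V)$. Consider the polynomial
\[ s_V(t)=(\xi+tH)^{r+1}=c_1^2-c_2+(r+1)(c_1\cdot H)\,t+\kappa H^2t^2 .\]
For large $c_2$ it has two real roots, and we call the larger one $t_V$. Let $\cM(r,\Lambda,c_2)$ be the moduli space of Gieseker semistable sheaves on $(S,H)$ with rank $r$, determinant $\Lambda$ and second Chern class $c_2$. For large $c_2$ it is irreducible, and its general point is a $\mu$-stable vector bundle \cite{GiesekerLi,OGrady}.

\begin{theorem}\label{thm-moduli}
Fix $S$, $H$, $r$ and $\Lambda$. For every sufficiently large $c_2$, a very general bundle $V$ in $\cM(r,\Lambda,c_2)$ has the following properties.
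\begin{enumerate}
\item $H^0(S,\Sym^kV\otimes\cO_S(mH))=0$ whenever $k\geq 1$ and $m\leq kt_V$.
\item The class $\xi+tH$ is ample for $t>t_V$, and it is not pseudoeffective for $t<t_V$.
\item The algebra
\[ R(V)=\bigoplus_{k\geq 0,\ m\in\ZZ}H^0(S,\Sym^kV\otimes\cO_S(mH))\]
is not finitely generated.
\end{enumerate}
\end{theorem}

Ampleness is an open condition. Hence, for large $c_2$ and general $V$, a twist $V(mH)$ is ample if and only if its Chern classes satisfy $c_1\cdot H>0$ and $c_1^2>c_2$. On $\PP^2$ this answers Le Potier's question in each rank for all but finitely many moduli spaces, counted up to twist. We do not make the bound on $c_2$ explicit, and we do not classify the cases below it.

When $S=\PP^2$, the algebra $R(V)$ is the Cox ring of $\PP(V)$, the sum of the spaces of sections of all line bundles. Part (3) then says that $\PP(V)$ is not a Mori dream space in the sense of \cite{HuKeel}. Projective bundles with irrational cones or with non-finitely generated section rings have been built before from special bundles, such as split bundles on abelian surfaces \cite{Cutkosky} and toric vector bundles \cite{GHPS}. Toric vector bundles of rank two, on the other hand, always give Mori dream spaces \cite{Gonzalez}. Theorem~\ref{thm-moduli} shows that over a surface the failure of finite generation is the typical behavior.

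\begin{example}
Let $S=\PP^2$, let $H$ be a line, and put $\Delta=2rc_2-(r-1)c_1^2$. Then
\[ t_V=\frac1r\left(\sqrt{\frac{\Delta}{r+1}}-c_1\right).\]
For large $\Delta$ and very general $V$, the nef and pseudoeffective cones of $\PP(V)$ coincide, and they are spanned by $H$ and $\xi+t_VH$. For instance, $t_V=\sqrt{c_2/3}$ if $r=2$ and $c_1=0$. If $\Delta/(r+1)$ is the square of a rational number, then the second ray is spanned by a nef line bundle with no effective power, as in Mumford's example over a curve.
\end{example}

The proof rests on two interpolation theorems. Fix $k\geq 1$, and let $W$ be a finite-dimensional space of holomorphic sections of a line bundle on a connected complex manifold. We say that points $p_1,\ldots,p_n$ \emph{kill} $W$ if no nonzero element of $W$ vanishes to order at least $k$ at all of them. This means that a jet map is injective. So if some $n$ points kill $W$, then $n$ general points do, and they can be chosen in any nonempty open subset.

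Let $N_k=H^0(\PP^{r-1},\cO(k))$. For a bounded set $P\subset\RR^2$ put
\[ W_k(P)=\bigoplus_{(i,j)\in P\cap\ZZ^2}N_k\,x^iy^j .\]
This is a space of sections on $(\CC^*)^2\times\PP^{r-1}$. If $P$ is a convex polygon with real vertices, let $\vol(P)$ be twice its area. We call $P$ \emph{full} if $n=\kappa\vol(P)$ is an integer and $n$ points kill $W_k(kP+v)$ for every $k\geq 1$ and every $v\in\RR^2$. Counting dimensions as $k\to\infty$ shows that fewer points could not do this. Fullness is preserved by translations and by $GL_2(\ZZ)$. Write $T(a,b)$ for the triangle with vertices $(0,0)$, $(a,0)$, $(0,b)$.

\begin{theorem}\label{thm-triangle}
There is a constant $a_0$, depending only on $r$, such that $T(a,b)$ is full for all real $a,b\geq a_0$ with $\kappa ab\in\ZZ$.
\end{theorem}

From triangles we pass to projective bundles.

\begin{theorem}\label{thm-points}
Let $V_0$ be a $\mu$-stable bundle of rank $r$ on $(S,H)$. Let $n$ be a sufficiently large integer, and let $t$ be the larger solution of $s_{V_0}(t)=n$. Then for all $k\geq 1$ and $m\leq kt$, the space $H^0(\PP(V_0),k\xi+mH)$ is killed by $n$ points.
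\end{theorem}

The analogous statement in rank one is the Nagata--Biran conjecture for a large number of points. It was recently proved by OpenAI \cite{OpenAISurfaces}, together with Nagata's conjecture \cite{OpenAINagata}; see Tevelev's exposition \cite{Tevelev} of the latter. In higher rank, the polarization $\xi+tH$ changes with $n$. Moreover, the imposed multiplicity equals the degree on the fibers, so it never becomes small compared with the polarization.

We take from \cite{OpenAINagata,OpenAISurfaces} the idea that a curve acquiring a node produces a polygon with an adjustable real shear, and the way this is used to change the shape of a triangle. Lemmas~\ref{lem-straight}--\ref{lem-shape} prove the vector-valued versions that we need. Lemma~\ref{lem-cut} is Dumnicki's cutting method \cite{Dumnicki}. These tools act only on the base, and they account for the points in groups whose size is a multiple of $\kappa$. To reach every $n$ we add Lemma~\ref{lem-rectangle}, which uses semistable bundles of rank $r+1$ on a complete intersection curve. For earlier uses of ruled degenerations in interpolation on surfaces, see \cite{Biran,Petrakiev}.

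\section{Proof of Theorem~\ref{thm-triangle}}

We give the argument in four steps and prove the lemmas it uses afterwards. All finite-dimensional spaces carry fixed norms, and $K$ denotes a constant independent of the small parameter $\epsilon>0$. We often use the following observation: if some points kill the span of linearly independent sections, then they still do so after a small perturbation of these sections near the points. Note also that the lattice points of $kT(a,b)+v$ lie in a lattice translate of $kT(a,b)$. Thus for the triangles $T(a,b)$ it suffices to treat $v=0$.

\smallskip
\emph{Step 1: $T(4,4)$ is full.} We use Nagata's theorem \cite{Nagata} that a plane curve with multiplicity at least $k$ at $16$ very general points $z_1,\ldots,z_{16}\in\CC^2$ has degree greater than $4k$. Let $f$ be an $N_k$-valued polynomial of degree at most $4k$, and let $f_i$ be its Taylor polynomial of degree $k-1$ at $z_i$. By Nagata's theorem the map $f\mapsto(f_i)$ is injective, so $\|f\|\leq K\sum_i\|f_i\|$.

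On $\PP^2\times\PP^{r-1}$ the bundle $M=\cO(1,1)$ has $M^{r+1}=\kappa$, and $\cO(k-1,k)\cdot M^r<k\kappa$. By Lemma~\ref{lem-ci} below, there are $\kappa$ points $(q_j,y_j)\in\CC^2\times\PP^{r-1}$ that kill the $N_k$-valued polynomials of degree at most $k-1$. Suppose that $f$ vanishes to order at least $k$ at the $16\kappa$ points $(z_i+\epsilon q_j,y_j)$. Since
\[ f(z_i+\epsilon z)=f_i(\epsilon z)+O(\epsilon^k\|f\|),\]
we get $\epsilon^{k-1}\|f_i\|\leq K\epsilon^k\|f\|$ for all $i$. For small $\epsilon$ this forces $f=0$.

\smallskip
\emph{Step 2: volumes divisible by $16$.} For a positive integer $N$, lines through $(0,4)$ cut $T(4N,4)$ into $N$ triangles equivalent to $T(4,4)$. So $T(4N,4)$ is full by Lemma~\ref{lem-cut}. Lemma~\ref{lem-shape} with $c=4$ now gives:
\begin{equation}\label{eq-16}
T(a,b)\text{ is full if } a,b\geq 12 \text{ and } ab\in16\ZZ .
\end{equation}
Let $Q$ be a triangle or a convex quadrilateral with rational vertices and $\vol(Q)\in16\ZZ$. By \eqref{eq-16} and Lemma~\ref{lem-straight}, the polygon $\lambda Q$ is full for all large integers $\lambda$.

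\smallskip
\emph{Step 3: one triangle in each residue class.} Let $\rho\in\ZZ/16\kappa\ZZ$. The integer $e=4\kappa+1$ is prime to $16\kappa$, so there is an integer $m\geq 3$ with $e^2m\equiv\rho$. Put $T=T(em/\kappa,e)$, so that $\kappa\vol(T)=e^2m$. The line $y=1$ meets $T$ in a segment of length $4m$, and the triangle above it has volume $16\kappa m$. Choose the rational number $x_0\in[1,9)$ for which
\[ \frac{em}{\kappa}+4m-2x_0\in16\ZZ .\]
The line $x=x_0$ cuts the part of $T$ below $y=1$ into the rectangle $[0,x_0]\times[0,1]$ and a trapezoid, whose volume is the number just displayed. Note that $2\kappa x_0\in\ZZ$.

Now scale the three pieces by a large integer $\lambda\equiv1\pmod{16\kappa}$. The upper triangle and the trapezoid become full by Step 2, and the rectangle becomes full by Lemma~\ref{lem-rectangle}. By Lemma~\ref{lem-cut}, the triangle $\lambda T=T(a_\rho,b_\rho)$ is full. It satisfies $\kappa a_\rho b_\rho\equiv\rho$ and $b_\rho\geq12$.

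\smallskip
\emph{Step 4: the general case.} Choose $a_0$ with $a_0\geq 3b_\rho$ and $a_0^2\geq(a_\rho+12)b_\rho$ for all $\rho$. Given $a,b\geq a_0$ with $\kappa ab\in\ZZ$, let $\rho$ be the class of $\kappa ab$ and put $c=b_\rho$. By Lemma~\ref{lem-shape} it suffices to show that $T(ab/c,c)$ is full. The line through $(0,c)$ and $(a_\rho,0)$ cuts this triangle into $T(a_\rho,b_\rho)$ and a second triangle. The second one has height $c\geq 12$, a horizontal base of length at least $12$, and volume $ab-a_\rho b_\rho\in16\ZZ$. It is full by Lemma~\ref{lem-straight}, applied with the linear form $y$, and by \eqref{eq-16}. Lemma~\ref{lem-cut} finishes the proof. \qed

\begin{lemma}\label{lem-ci}
Let $M$ be a very ample divisor on a smooth projective variety of dimension $d\geq 2$. Suppose that $d$ members of $|M|$ meet transversally in the points $p_1,\ldots,p_n$, where $n=M^d$. If an effective divisor $D$ has multiplicity at least $k$ at every $p_i$, then $D\cdot M^{d-1}\geq kn$.
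\end{lemma}

\begin{proof}
On the blowup of the points, $M-\sum E_i$ is base point free and $D-k\sum E_i$ is effective. Hence
\[ 0\leq \Big(D-k\sum E_i\Big)\cdot\Big(M-\sum E_i\Big)^{d-1}=D\cdot M^{d-1}-kn. \qedhere\]
\end{proof}

\begin{lemma}\label{lem-sum}
Let $W=W'\oplus W''$, where $W''$ is killed by $n''$ points. Suppose that for every $\eta>0$ there are $n'$ points with the following property: each $f=f'+f''\in W$ that vanishes to order at least $k$ at these points satisfies $\|f'\|\leq\eta\|f''\|$. Then $W$ is killed by $n'+n''$ points.
\end{lemma}

\begin{proof}
Fix $n''$ points that kill $W''$. If $f$ vanishes to order at least $k$ there, then $\|f''\|\leq K\|f'\|$. Now take $\eta<1/K$.
\end{proof}

\begin{lemma}\label{lem-cut}
If a line cuts a convex polygon $P$ into two full polygons $P'$ and $P''$, then $P$ is full.
\end{lemma}

\begin{proof}
There are a real linear form $\omega=(\omega_1,\omega_2)$ and a number $c$ such that $kP'+v$ is the part of $kP+v$ where $\omega\leq c$. Write $W_k(kP+v)=W'\oplus W''$, where the exponents in $W'$ satisfy $\omega\leq c$ and those in $W''$ satisfy $\omega\geq c'$ for some $c'>c$. The space $W''$ is killed by $\kappa\vol(P'')$ points. Choose $\kappa\vol(P')$ points that kill $W'$, and translate them by $(\epsilon^{\omega_1},\epsilon^{\omega_2})\in(\CC^*)^2$. If $f$ vanishes to order at least $k$ at the translated points, then $f(\epsilon^{\omega_1}x,\epsilon^{\omega_2}y)$ does so at the original ones. This gives $\epsilon^{c}\|f'\|\leq K\epsilon^{c'}\|f''\|$, and Lemma~\ref{lem-sum} applies.
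\end{proof}

\begin{lemma}\label{lem-straight}
Let $\omega$ be a primitive integral linear form. Let $P$ be a triangle, or a convex quadrilateral with a diagonal on which $\omega$ is constant, and let $w$ be the length of $\omega(P)$. If $T(w,\vol(P)/w)$ is full, then $P$ is full.
\end{lemma}

\begin{proof}
For any convex polygon $P$, let $P^\flat$ be obtained by sliding each vertical chord of $P$ until its lower end lies on the $x$-axis. We claim that $P$ is full if $P^\flat$ is. Let the lattice points of $kP+v$ with first coordinate $i$ be $(i,j_i),\ldots,(i,j_i+d_i)$. Then $W_k(kP+v)$ is the direct sum of the spaces
\[ N_k\,x^iy^{j_i}\Big(\frac{y-1}{\epsilon}\Big)^j,\qquad 0\leq j\leq d_i.\]
In the coordinate $Y=(y-1)/\epsilon$, the displayed functions tend to $x^iY^j$ as $\epsilon\to0$. The exponents $(i,j)$ are distinct and lie in a translate of $kP^\flat$. This proves the claim.

In the situation of the lemma we may assume that $\omega=x$. Then $P^\flat$ is a triangle with a horizontal base of length $w$. Sliding its horizontal chords to the $y$-axis gives $T(w,\vol(P)/w)$.
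\end{proof}

In the next lemma, an $N_k$-valued function on $\Omega$ is regarded as a section on $\Omega\times\PP^{r-1}$.

\begin{lemma}\label{lem-node}
Let $\Omega$ be a ball around the origin in $\CC^2$, with coordinates $u,v$. Let $G_0\supset G_1\supset\cdots$ be finite-dimensional spaces of holomorphic maps $\Omega\to N_k$ with $uvG_{j+1}\subset G_j$. Let $h>0$, put $J=\lfloor kh\rfloor$, and let $\ell$ be an affine function that is positive on $[0,h)$. Assume the following.
\begin{enumerate}
\item For $0\leq j\leq J$ and $g\in G_j\setminus uvG_{j+1}$,
\[ \ord_u g(u,0)+\ord_v g(0,v)\leq k\ell(j/k).\]
\item For some $\theta\in[0,1]$, the polygon
\[ P_\theta=\{(x,y): 0\leq y\leq h,\ -\theta\ell(y)\leq x\leq(1-\theta)\ell(y)\}\]
is full.
\item The space $G_{J+1}$ is killed by $n''$ points.
\end{enumerate}
Then $G_0$ is killed by $\kappa\vol(P_\theta)+n''$ points.
\end{lemma}

\begin{proof}
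Choose $n'=\kappa\vol(P_\theta)$ points $p_1,\ldots,p_{n'}$ that kill $W_k(kP_\theta)$. A small change of $\theta$ adds no lattice points to the compact set $kP_\theta$. So we may keep these points and assume that $\theta$ is irrational.

Give $u$ and $v$ the weights $\theta$ and $1-\theta$. Distinct monomials then have distinct weights. Fix $j\leq J$, put $\ell_j=k\ell(j/k)$, and choose a complement $B_j$ of $uvG_{j+1}$ in $G_j$. Let $g\in B_j[\delta]$ be a polynomial with nonzero constant term, and let $\tilde g$ be the function obtained by substituting $\delta=uv$. On the two axes $\tilde g$ agrees with the constant term of $g$. By (1), it therefore contains monomials $u^{i_1}$ and $v^{i_2}$ with $i_1+i_2\leq\ell_j$. Let $wu^av^b$, with $0\neq w\in N_k$, be the term of lowest weight in $\tilde g$, and call its weight $\nu(g)$. Then
\[ \theta a+(1-\theta)b=\nu(g)\leq\min\{\theta i_1,(1-\theta)i_2\}\leq\theta(1-\theta)\ell_j .\]
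Thus $\nu$ takes finitely many values, and $-\theta\ell_j\leq a-b\leq(1-\theta)\ell_j$. Put $\sigma(g)=wx^{a-b}$. We have shown that $\sigma(g)y^j\in W_k(kP_\theta)$.

Among all families $(g_{ji})_i$ in $B_j[\delta]$ whose constant terms form a basis of $B_j$, choose one with $\sum_i\nu(g_{ji})$ maximal. We claim that the elements $\sigma(g_{ji})=w_ix^{a_i-b_i}$ are linearly independent. If not, there is a relation $\sum_{i\in I}\lambda_iw_i=0$ in which all $\lambda_i$ are nonzero and $a_i-b_i$ is constant on $I$. Pick $i_0\in I$ with $b_{i_0}$ maximal, and replace $g_{ji_0}$ by
\[ \sum_{i\in I}\lambda_i\delta^{b_{i_0}-b_i}g_{ji}.\]
The constant terms still form a basis, and $\nu(g_{ji_0})$ has increased. This contradiction proves the claim.

From now on $\delta$ is a small positive number. Consider the functions
\[ F_{ji}(x,y)=y^j\,\delta^{-\nu(g_{ji})}\,\tilde g_{ji}(\delta^\theta x,\delta^{1-\theta}/x).\]
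As $\delta\to0$ they tend to $\sigma(g_{ji})y^j$, locally uniformly on $(\CC^*)^2$. Fix $\delta$ so small that the $F_{ji}$ are linearly independent and $p_1,\ldots,p_{n'}$ kill their span. We may also assume that, for every $j\leq J$, the values $g_{ji}(\delta)$ form a basis of $B_j$ and $G_j=B_j\oplus(uv-\delta)G_{j+1}$. Then $G_0=W'\oplus W''$ with
\[ W'=\bigoplus_{j=0}^J(uv-\delta)^jB_j,\qquad W''=(uv-\delta)^{J+1}G_{J+1}.\]
By (3), the space $W''$ is killed by $n''$ general points.

Use the coordinates $x,y$ defined by $u=\delta^\theta x$ and $uv=\delta+\epsilon y$ to place the points $p_1,\ldots,p_{n'}$ in $\Omega\times\PP^{r-1}$. As $\epsilon\to0$,
\[ \epsilon^{-j}\delta^{-\nu(g_{ji})}(uv-\delta)^jg_{ji}(\delta)\longrightarrow F_{ji}.\]
Hence, in these coordinates, the jets of $f'\in W'$ at the chosen points have norm at least $K^{-1}\epsilon^J\|f'\|$. The jets of $f''\in W''$ have norm at most $K\epsilon^{J+1}\|f''\|$. Lemma~\ref{lem-sum} completes the proof.
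\end{proof}

\begin{lemma}\label{lem-shape}
Let $0<c\leq\min\{a,b\}/3$. If $T(ab/c,c)$ is full, then $T(a,b)$ is full.
\end{lemma}

\begin{proof}
Give $x$ and $y$ the degrees $1/a$ and $1/b$. The nodal cubic $\gamma=y^2-x^2-x^3$ has degree $1/h$, where $h=\min\{a/3,b/2\}\geq c$. Near the origin $\gamma=uv$ in suitable holomorphic coordinates. Let $G_j$ be the space of $N_k$-valued polynomials of degree at most $k-j/h$. Then $G_0=W_k(kT(a,b))$, and $G_j=0$ for $j>kh$.

An element $g\in G_j\setminus\gamma G_{j+1}$ is not divisible by $\gamma$. Under the parametrization $x=s^2-1$, $y=s(s^2-1)$ of the cubic, it becomes a nonzero polynomial in $s$ of degree at most
\[ (k-j/h)\max\{2a,3b\}=(k-j/h)\ell_0,\qquad\text{where } \ell_0=ab/h.\]
The two branches at the node correspond to $s=\pm1$. So condition (1) of Lemma~\ref{lem-node} holds with $\ell(y)=(1-y/h)\ell_0$, and condition (3) holds with $n''=0$.

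The triangle $P_\theta$ has vertices $(-\theta\ell_0,0)$, $((1-\theta)\ell_0,0)$, $(0,h)$, and its volume is $ab$. Put $w=ab/c$, so that $w\geq\ell_0\geq h$. Let $m=\lfloor w/h\rfloor$ and define $\theta\in[0,1]$ by $\theta\ell_0=w-mh$. Then $mh\geq(1-\theta)\ell_0$, so the form $x+my$ maps $P_\theta$ onto the interval $[-\theta\ell_0,mh]$ of length $w$. By Lemma~\ref{lem-straight}, the triangle $P_\theta$ is full. Now apply Lemma~\ref{lem-node}.
\end{proof}

\begin{lemma}\label{lem-rectangle}
Let $b$ be a positive integer, and let $a\geq2r+1$ be such that $n=2\kappa ab$ is an integer. Then the rectangle $[0,a]\times[0,b]$ is full.
\end{lemma}

\begin{proof}
On $Y=\PP^1\times\PP^1\times\PP^{r-1}$ put $M=\cO(1,b,1)$ and $F=\cO(1,0,0)$. Let $d=\lfloor ka\rfloor-k$. It suffices to show that $n$ points kill $W=H^0(Y,kM+dF)$.

Let $\Gamma$ be the smooth irreducible curve cut out by $r$ general sections of $M$, and let $g$ be its genus. We have
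\[ F\cdot\Gamma=rb,\qquad M\cdot\Gamma=2\kappa b,\qquad 2g-2=2r\big((r-1)b-1\big).\]
In particular, $g\geq1$. A nonzero element of $W$ vanishes along $\Gamma$ to order at most $k$. This follows from Lemma~\ref{lem-ci}, applied to a general fiber of the first projection of $Y$ and its $rb$ points on $\Gamma$.

Filter $W$ by the order of vanishing along $\Gamma$. The conormal bundle of $\Gamma$ is $(M|_\Gamma^{-1})^{\oplus r}$. So the associated graded space of $W$ embeds in
\[ \overline W=H^0\big(\Gamma,\Sym^k\cE\otimes\cO_\Gamma(dF)\big),\qquad\text{where } \cE=M|_\Gamma\oplus\cO_\Gamma^{\oplus r}.\]
We regard $\overline W$ as a space of sections on $\PP(\cE)$, which contains the normal bundle of $\Gamma$ as an open subset. Take local coordinates $(z,w_1,\ldots,w_r)$ on $Y$ with $\Gamma=\{w=0\}$. If $f\in W$ has order $j$ along $\Gamma$, then $\epsilon^{-j}f(z,\epsilon w)$ tends to the image of $f$ in $\overline W$. Applying this to a basis adapted to the filtration, we see that it is enough to kill $\overline W$ by $n$ points of $\PP(\cE)$.

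Since $g\geq1$, there is a semistable bundle $\cU$ on $\Gamma$ of rank $r+1$ and degree $2\kappa b-n$. Its slope is $-rb(a-1)$. Thus $\Sym^k\cU\otimes\cO_\Gamma(dF)$ is semistable of slope $rb(\lfloor ka\rfloor-ka)\leq0$. Only finitely many line bundles of degree zero map nontrivially to such a bundle. After twisting $\cU$ by a general line bundle of degree zero, we therefore have
\begin{equation}\label{eq-U}
H^0\big(\Gamma,\Sym^k\cU\otimes\cO_\Gamma(dF)\big)=0.
\end{equation}

The bundle $\cU^\vee\otimes\cE$ is a sum of semistable bundles of slope at least $rb(a-1)\geq2r^2b>2g-1$, so it is globally generated. By Bertini's theorem, the determinant of a general map $\cU\to\cE$ has only simple zeros, and there are $\deg\cE-\deg\cU=n$ of them. The cokernels at these zeros are $n$ points of $\PP(\cE)$. Near one of the zeros, choose a coordinate $z$ and a frame $e_0,\ldots,e_r$ of $\cE$ such that $ze_0,e_1,\ldots,e_r$ is a frame of $\cU$. A section of $\Sym^k\cE$ vanishes to order at least $k$ at the corresponding point exactly when the coefficient of each monomial $e_0^{i_0}\cdots e_r^{i_r}$ is divisible by $z^{i_0}$. This says that the section lies in $\Sym^k\cU$. By \eqref{eq-U}, the $n$ points kill $\overline W$.
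\end{proof}

\section{Proof of Theorem~\ref{thm-points}}

We will apply Lemma~\ref{lem-node} to a nodal curve on $S$. Put
\[ \mu(t)=\frac{c_1(V_0)\cdot H}{r}+tH^2 .\]
Fix an integer $t_0$ such that $M=\xi+t_0H$ is very ample on $\PP(V_0)$, and let $n_0=s_{V_0}(t_0)$. Note that $r\mu(t_0)=M^r\cdot H>0$.

We first find an irreducible curve $\Gamma\in|qH|$, for some $q>0$, with an ordinary node $o$, such that $V_0$ pulls back to a semistable bundle on the normalization $\tilde\Gamma$. Let $q_1H$ be twice a very ample divisor, with $q_1$ large. By the restriction theorem of Mehta and Ramanathan \cite{MR}, the bundle $V_0$ is semistable on two general curves $\Gamma_1,\Gamma_2\in|q_1H|$. Take $o\in\Gamma_1\cap\Gamma_2$ and $q=2q_1$. On the blowup of $S$ at $o$, with exceptional curve $E$, the system $|qH-2E|$ is very ample and contains the strict transform of $\Gamma_1+\Gamma_2$. A bundle of rank $r$ on a smooth curve is semistable if and only if $\xi-c_1/r$ is nef \cite[Proposition 6.4.11]{Lazarsfeld}. So this class is nef over the strict transform of $\Gamma_1+\Gamma_2$, and therefore over a very general member $\tilde\Gamma$ of $|qH-2E|$ \cite[Proposition 1.4.14]{Lazarsfeld}. Such a member is smooth and irreducible, and it meets $E$ transversally in two points. Its image in $S$ is the required curve $\Gamma$.

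Let $\gamma\in H^0(S,qH)$ define $\Gamma$, and let $\gamma_\infty\in H^0(S,qH)$ be nonzero at $o$. Choose holomorphic coordinates at $o$ with $\gamma/\gamma_\infty=uv$, and trivialize $V_0$ and $\cO_S(H)$ near $o$. None of these choices depends on $n$.

Now let $n$ be large, so that $t>t_0$, and fix $k\geq1$ and $m\leq kt$. Define
\[ G_j=\gamma_\infty^j\cdot H^0\big(S,\Sym^kV_0\otimes\cO_S((m-jq)H)\big).\]
These are spaces of $N_k$-valued functions near $o$. They satisfy $G_{j+1}\subset G_j$ and $uvG_{j+1}\subset G_j$, and $G_0$ is the space to be killed. Put
\[ h=\frac{t-t_0}{q},\qquad \ell(y)=q\,\mu(t-qy).\]
We check the three conditions of Lemma~\ref{lem-node}.

An element of $G_j\setminus uvG_{j+1}$ comes from a section that does not vanish on $\Gamma$. It gives a nonzero section of the semistable bundle $\Sym^kV_0\otimes\cO((m-jq)H)$ on $\tilde\Gamma$, whose slope is at most $k\ell(j/k)$. The number of zeros of such a section, counted with multiplicity, is at most the slope. This proves (1).

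The polygon $P_\theta$ is a trapezoid of height $h$. Its parallel sides have lengths $\ell(0)=q\mu(t)$ and $\ell(h)=q\mu(t_0)$. Hence
\[ \kappa\vol(P_\theta)=\kappa(t-t_0)\big(\mu(t)+\mu(t_0)\big)=s_{V_0}(t)-s_{V_0}(t_0)=n-n_0 .\]
The diagonal from $(-\theta\ell(0),0)$ to $((1-\theta)\ell(h),h)$ has direction
\[ \big(\ell(h)/h+\theta q^2H^2,\ 1\big).\]
Since $q^2H^2\geq1$, we can choose $\theta\in[0,1]$ so that the first entry is an integer $e$. The form $x-ey$ is then constant on this diagonal, and it maps $P_\theta$ onto an interval of length $\ell(0)+\ell(h)$. For large $n$ both this length and $h$ exceed $a_0$. By Theorem~\ref{thm-triangle} and Lemma~\ref{lem-straight}, the trapezoid $P_\theta$ is full. This proves (2).

Finally, up to the factor $\gamma_\infty^{J+1}$, the space $G_{J+1}$ is $H^0(\PP(V_0),k\xi+m'H)$ with $m'=m-(J+1)q<kt_0$. Since
\[ (k\xi+m'H)\cdot M^r=kn_0-(kt_0-m')\,H\cdot M^r<kn_0,\]
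Lemma~\ref{lem-ci} shows that it is killed by $n_0$ points. This proves (3), and Lemma~\ref{lem-node} shows that $G_0$ is killed by $(n-n_0)+n_0=n$ points. \qed

\section{The moduli space $\cM(r,\Lambda,c_2)$}

To pass from points on $\PP(V_0)$ to general bundles, we specialize to a sheaf that is not locally free. We need the following result; see also \cite[Sections 9.3 and 9.4]{HuybrechtsLehn}.

\begin{theorem}[Gieseker--Li \cite{GiesekerLi}, O'Grady \cite{OGrady}]\label{thm-irr}
Fix $S$, $H$, $r$ and $\Lambda$. For all sufficiently large $c_2$, the space $\cM(r,\Lambda,c_2)$ is nonempty and irreducible, and the $\mu$-stable vector bundles form a dense open subset of it.
\end{theorem}

The second ingredient is an ampleness criterion. For a divisor $L$ on a projective variety $X$ of dimension $d$, let
\[ \hat h^i(L)=\limsup_{k\to\infty}\frac{h^i(X,kL)}{k^d/d!}.\]
These functions extend to continuous homogeneous functions of real numerical classes.

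\begin{theorem}[de Fernex--K\"uronya--Lazarsfeld {\cite[Theorem 4.1]{dFKL}}]\label{thm-dFKL}
Suppose that there are a very ample divisor $A$ and a number $\epsilon>0$ such that $\hat h^i(L-sA)=0$ for all $i>0$ and $0\leq s<\epsilon$. Then $L$ is ample.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm-moduli}}

(1) Fix a $\mu$-stable bundle $V_0$ of rank $r$ and determinant $\Lambda$. Let $c_2$ be large, and put $n=c_2-c_2(V_0)$. For $V$ in $\cM(r,\Lambda,c_2)$ we have $s_V=s_{V_0}-n$, so $t_V$ is the larger solution of $s_{V_0}(t)=n$.

Fix $k\geq1$ and $m\leq kt_V$. By Theorem~\ref{thm-points}, there are points $p_1,\ldots,p_n\in\PP(V_0)$ that kill $H^0(\PP(V_0),k\xi+mH)$. We may assume that they lie over distinct points $z_i\in S$. They define a surjection $V_0\to\bigoplus_i\CC_{z_i}$. Its kernel $V'$ is $\mu$-stable and gives a point of $\cM(r,\Lambda,c_2)$.

Near $z_i$ we have $V'=\mathfrak m e_1\oplus\cO e_2\oplus\cdots\oplus\cO e_r$ for a suitable frame of $V_0$, where $\mathfrak m$ is the ideal of $z_i$. This ideal is generated by a regular sequence, so $\Sym^j\mathfrak m=\mathfrak m^j$. It follows that $\Sym^kV'$ is the subsheaf of $\Sym^kV_0$ whose sections vanish to order at least $k$ at the points $p_i$. Therefore
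\[ H^0\big(S,\Sym^kV'\otimes\cO_S(mH)\big)=0 .\]

Let $\cV$ be a flat family of sheaves on $S$ having $V'$ as a fiber. Near each point of this fiber, $\cV$ has a presentation $0\to\cO\to\cO^{r+1}\to\cV\to0$. So $\Sym^k\cV$ is locally the cokernel of a map
\[ \Sym^{k-1}\cO^{r+1}\longrightarrow\Sym^k\cO^{r+1}.\]
On the fiber this map is multiplication by a nonzero linear form, so it is injective. Thus $\Sym^k\cV$ is flat near the fiber, and semicontinuity applies. Taking for $\cV$ the universal family over the Quot scheme from which $\cM(r,\Lambda,c_2)$ is constructed, we find that the vanishing in (1) holds on a nonempty open subset of the moduli space. This subset is dense by Theorem~\ref{thm-irr}. There are countably many pairs $(k,m)$, so (1) follows.

\smallskip
(2) Let $V$ be a $\mu$-stable bundle satisfying (1), and write $\tau=t_V$ and $V_{k,m}=\Sym^kV\otimes\cO_S(mH)$. Since $\tau$ is the larger of two simple roots of $s_V$, the number
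\[ \mu=\frac{c_1(V)\cdot H}{r}+\tau H^2=\frac{s_V'(\tau)}{r(r+1)}\]
is positive. By \cite{MR}, there is a smooth curve $C\in|qH|$, for some $q>0$, on which $V$ is semistable. For $m>k\tau$ the bundle $V_{k,m}|_C$ is semistable of slope greater than $kq\mu$. So for large $k$ its first cohomology vanishes. The exact sequence
\[ 0\to V_{k,m-q}\to V_{k,m}\to V_{k,m}|_C\to0\]
then shows that
\begin{equation}\label{eq-mono}
h^1(V_{k,m})\leq h^1(V_{k,m-q}),\qquad h^2(V_{k,m})=h^2(V_{k,m-q})\qquad\text{for } m>k\tau .
\end{equation}
Together with Serre vanishing, this gives $h^2(V_{k,m})=0$ for $m>k\tau-q$.

If $k\tau-q<m\leq k\tau$, then also $h^0(V_{k,m})=0$ by (1). By Riemann--Roch on $\PP(V)$ and the equality $s_V(\tau)=0$, we get
\[ h^1(V_{k,m})=-\chi(V_{k,m})=-\frac{(k\xi+mH)^{r+1}}{(r+1)!}+O(k^r)=O(k^r).\]
By \eqref{eq-mono} the same bound holds for all $m>k\tau$. The cohomology of $k\xi+mH$ on $\PP(V)$ is that of $V_{k,m}$ on $S$, and $\dim\PP(V)=r+1$. Hence $\hat h^i(\xi+tH)=0$ for all $i>0$ and $t>\tau$. Theorem~\ref{thm-dFKL}, with $A=\xi+t_1H$ for a large integer $t_1$, shows that $\xi+tH$ is ample for all rational $t>\tau$. By convexity it is ample for all real $t>\tau$.

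In particular, $\xi+\tau H$ is nef. For $t<\tau$ we have
\[ (\xi+\tau H)^r\cdot(\xi+tH)=(t-\tau)\,r\mu<0,\]
so $\xi+tH$ is not pseudoeffective.

\smallskip
(3) By (1), a nonconstant homogeneous element of $R(V)$ has degree $(k,m)$ with $m>k\tau$. If $R(V)$ were finitely generated, there would be an $\epsilon>0$ such that $m\geq k(\tau+\epsilon)$ for all nonzero homogeneous elements. This contradicts the ampleness of $\xi+tH$ for $\tau<t<\tau+\epsilon$. \qed

\begin{remark}
Explicit cases can be obtained on $\PP^2$ with $r=2$, $c_1=0$ and $c_2=3N$, for any $N\geq10$. Repeat Step 1 of Section 2 with $N$ points instead of $16$, using Nagata's inequality for $N$ points \cite{OpenAINagata}. This shows that $3N$ points kill $H^0(\PP^2\times\PP^1,\cO(m,k))$ for $m\leq k\sqrt N$. For general points, the corresponding kernel $V'\subset\cO^{\oplus2}$ is Gieseker stable, because each of its rank one subsheaves with $c_1=0$ is the ideal of a scheme of length at least $3N-1$. The moduli space is irreducible by \cite{DLP}, so the proof above applies with $t_V=\sqrt N$. For example, if $c_2=30$, then the nef and pseudoeffective cones of the threefold $\PP(V)$ are spanned by $H$ and $\xi+\sqrt{10}\,H$.
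\end{remark}

\end{document}
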